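\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hypo}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H_N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sine}{Sine}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Universality in singular several-matrix models]{Universality in singular several-matrix models\\ via rotations of the eigenvectors}
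\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any real symmetric or Hermitian random matrix whose variance and Fisher information are of the same order as for the GOE or GUE. We prove that the bulk statistics of $X+B$ are close to the Gaussian ones, at most energies, for every deterministic $B$ outside a bounded number of arbitrarily small balls. Exceptional sources $B$ do exist. As a consequence, we obtain universality in several-matrix models with no smallness, convexity or smoothness assumption on the interaction. This applies to Yang--Mills matrix integrals with massless fermions, and to all rotation invariant states of energy $O(N^2)$ in confined matrix quantum mechanics. Both applications are false for a single matrix.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Wigner predicted that, at the scale of the eigenvalue spacing, the spectrum of a large and complicated matrix remembers only its symmetry class. In the bulk, the limit should be the process $\Sine_1$ of the GOE for real symmetric matrices, and the process $\Sine_2$ of the GUE for Hermitian ones.

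This prediction has been confirmed for matrices with independent entries \cite{Jo,ESY,TV}, also in the presence of an external source \cite{LSSY}, and for entries whose correlations decay \cite{Che,AEK,EKS}. It has also been confirmed for invariant ensembles and $\beta$-models with a regular potential \cite{BEY,Sh,BFG}, and for sums of independent invariant matrices \cite{CL}.

Interacting several-matrix models belong to neither family. Figalli and Guionnet \cite{FG} considered densities proportional to
$$e^{aN\Tr V(X_1,\ldots,X_d)-N\sum_k\Tr W_k(X_k)},$$
with $W_k$ smooth and uniformly convex, $V$ analytic, and $a$ small. They proved bulk and edge universality by building approximate transport maps, and deduced it for polynomials in Gaussian matrices which are close to a linear one. Their motivation was the belief that universality is a general property of such models. The restriction on the polynomial was recently lifted in the bulk by Guionnet, Huang and Wang \cite{GHW}, for independent Wigner matrices. Their proof uses the characterization of $\Sine_\beta$ by loop equations due to Bourgade and Huang \cite{BH}.

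Many models of physics escape these methods for a reason unrelated to the size of the coupling. Integrating out massless fermions produces a determinant, so that the potential has logarithmic singularities. In matrix quantum mechanics the density is $|\psi|^2$, and little is known about $\psi$ beyond its energy. At this level of regularity universality is false for one matrix. Indeed, multiply the GUE density by the square of the discriminant. This weight is a fermion determinant, the result is a state of energy $O(N^2)$ of the harmonic oscillator, and the bulk limit is $\Sine_6$.

The aim of this paper is to show that such counterexamples are always isolated. Our only assumption on a random matrix $X$ is that its variance and its Fisher information are of Gaussian order. We prove that, for every $\varepsilon>0$, the deterministic matrices $B$ for which the bulk statistics of $X+B$ are $\varepsilon$-far from the universal ones lie, modulo multiples of the identity, in a bounded number of arbitrarily small balls (Theorem \ref{main}). This number depends neither on $N$ nor on the law of $X$, although $B$ ranges over a space of dimension of order $N^2$.

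In a several-matrix model, the other matrices can play the role of $B$. We deduce that $X_1+\theta Y$ is universal for almost every $\theta$, where $Y$ is any non-scalar function of $X_2,\ldots,X_d$ and of deterministic matrices. If the model is invariant under rotations of $(X_1,\ldots,X_d)$, no direction can be exceptional, and each $X_k$ is universal as soon as $d\ge2$. That universality should appear along a line $X+\theta Y$ is the idea behind the level dynamics of Pechukas and Yukawa \cite{Pe,Yu}. The statement is also reminiscent of Marstrand's projection theorem \cite{Ma}.

The proof has two parts. The diagonal entries of the logarithmic gradient of the density, in the eigenbasis of $X+B$, are the forces acting on the eigenvalues. We first show that the statistics are universal when these forces vary slowly along the spectrum. This is in the spirit of the Dirichlet form estimates of Erd\H{o}s, Schlein and Yau \cite{ESY}, and we identify the limit by \cite{BH}. We then show that rapidly oscillating functions of $X+B$ and of $X+B'$ are nearly orthogonal. By Bessel's inequality, the gradient can have a large component along only a few of them.

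The orthogonality is the main step. It comes from rotating eigenvectors with nearby eigenvalues, along the vector fields which generate the eigenvector flow of \cite{BY}. These rotations yield a local form of the subordination property of free probability \cite{V1,Bi,V3}, even though no freeness is present. A blow-up argument turns it into a zero--one law for the overlaps between the two eigenbases. Our use of the Fisher information owes much to Voiculescu's conjugate variables \cite{V2}, and to Dabrowski's proof that they forbid almost central elements \cite{Da}.

The results, and their limits, are stated in the next section.

\section{Statement of the results}

Let $\HH$ be the space of $N\times N$ real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrices, with the scalar product $\Tr(AB)$. We write $\tr=\frac1N\Tr$ and $\av_i=\frac1N\sum_{i=1}^N$, and $\|\cdot\|$ is the operator norm. If a random matrix $X$ has a density $p\in W^{1,1}(\HH)$, its \emph{score} and its \emph{Fisher information} are
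$$\xi:=-\frac{2}{\beta N}\,\frac{\nabla p}{p}(X),\qquad \Phi(X):=\E\tr\xi^2 .$$
For the GOE and the GUE, scaled to have limiting spectrum $[-2,2]$, one has $\xi=X$. In general,
\begin{equation}\label{ibp}
\E\operatorname{div}F(X)=\frac{\beta N}{2}\,\E\Tr\bigl(\xi F(X)\bigr)
\end{equation}
for every bounded $C^1$ vector field $F$ with bounded derivative.

\begin{hypo}\label{hypo}
The matrix $X$ has a density in $W^{1,1}(\HH)$, and $\E\tr X^2\le K$ and $\Phi(X)\le K$ for a constant $K\ge1$ independent of $N$.
\end{hypo}

\begin{rem}
Nothing is assumed about independence, invariance, concentration, or convergence of the spectral measure. The density may vanish on hypersurfaces. Adding a deterministic matrix to $X$ does not change $\xi$. For a density proportional to $e^{-N\Tr V(X_1,\ldots,X_d)}$ with $V$ a polynomial, the score of $X_1$ given the other matrices is a polynomial. Its Fisher information is therefore bounded as soon as the moments are, whatever the coupling.
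\end{rem}

Let $H$ be a random matrix with eigenvalues $\lambda_1\le\cdots\le\lambda_N$ and eigenvectors $u_i$, and set $m(z):=\tr(H-z)^{-1}$. To describe its local statistics we fix:
\begin{itemize}
\item[-] a sequence $\eta_N\to0$ with $N\eta_N\to\infty$, which is the scale at which the density is measured;
\item[-] a bounded interval $I\subset\R$;
\item[-] a bounded continuous real function $f(\rho,\Pi)$ of a number $\rho\ge0$ and a locally finite point configuration $\Pi$ on $\R$, for the vague topology.
\end{itemize}
Let $\Sine_\beta(\rho)$ be the bulk limit of the GOE or GUE, scaled to have intensity $\rho$ (it is empty if $\rho=0$), and put $\bar f(\rho):=\E f(\rho,\Sine_\beta(\rho))$. We define
$$\rho_H(E):=\frac1\pi\Im m(E+\ii\eta_N),\qquad \Pi_H(E):=\sum_i\delta_{N(\lambda_i-E)},$$
$$\Err_N(H):=\int_I\Bigl|\E f\bigl(\rho_H(E),\Pi_H(E)\bigr)-\E\bar f\bigl(\rho_H(E)\bigr)\Bigr|\,dE .$$
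A sequence of random matrices \emph{has sine statistics} if $\Err_N(H)\to0$ for all choices of $\eta_N$, $I$ and $f$. This property is unchanged when $H$ is multiplied by a positive constant. If the spectral measure has a deterministic limit with density $\rho$, we may let $\eta_N$ decrease slowly. We then recover the usual statement that $\Pi_H(E)$ converges in law to $\Sine_\beta(\rho(E))$, in measure with respect to $E$.

Suppose that $H$ has score $\xi$. The force on the $i$-th eigenvalue is
$$s_i:=\E\bigl[u_i^*\xi u_i\,\big|\,\lambda_1,\ldots,\lambda_N\bigr],\qquad\text{and}\qquad \E\av_i s_i^2\le\Phi(H).$$
For $j\ge0$ let $J_j(x)$ be the dyadic interval of length $2^{-j}$ containing $x$. Given $\ell\ge0$, let $\bar s(x)$ be the mean of the $s_k$ with $\lambda_k\in J_\ell(x)$, or zero if there is none, and set
$$\osc_\ell(H):=\E\av_i|s_i-\bar s(\lambda_i)|\le\Phi(H)^{1/2}.$$
Our first result says that this quantity controls the local statistics.

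\begin{thm}\label{crit}
Fix $K,(\eta_N),I,f$. For every $\varepsilon>0$ there is $\varepsilon'>0$ with the following property. For every $\ell$ there is $N_0$ such that, if $N\ge N_0$ and $H$ satisfies Hypothesis \ref{hypo}, then
$$\osc_\ell(H)\le\varepsilon'\quad\Longrightarrow\quad\Err_N(H)\le\varepsilon .$$
\end{thm}

The second result says that the forces cannot oscillate for many external sources at once. A multiple of the identity only translates the spectrum, so we compare sources by
$$\dist(B,B'):=\inf_{c\in\R}\tr\min\bigl(|B-B'-c|,1\bigr).$$

\begin{thm}\label{bessel}
For all $K,r,\gamma>0$ there are $\ell$ and $N_0$ such that the following holds for $N\ge N_0$ and all $L\ge1$. Let $X$ satisfy Hypothesis \ref{hypo}, and let $B_1,\ldots,B_L\in\HH$ be deterministic, with $\tr B_k^2\le K$ and $\dist(B_k,B_l)\ge r$ for $k\ne l$. Then
$$\frac1L\sum_{k=1}^L\osc_\ell(X+B_k)\le2\sqrt{K\Bigl(\frac1L+\gamma\Bigr)} .$$
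\end{thm}

Theorem \ref{bessel} is proved in Section \ref{rot} and Theorem \ref{crit} in Section \ref{univ}. Together they give our main result.

\begin{thm}\label{main}
Fix $K,(\eta_N),I,f$ and $\varepsilon>0$. There is an integer $L$ such that, for every $r>0$ and all $N\ge N_0(r)$, the following holds. If $X$ satisfies Hypothesis \ref{hypo}, then the set
$$\bigl\{B\in\HH:\ \tr B^2\le K,\ \Err_N(X+B)>\varepsilon\bigr\}$$
does not contain $L$ matrices at mutual distance at least $r$. In particular, it is covered by fewer than $L$ balls of radius $r$.
\end{thm}

The exceptional sources are avoided as soon as there is a little independent randomness, or a symmetry.

\begin{cor}\label{source}
Let $X$ satisfy Hypothesis \ref{hypo}.
\begin{itemize}
\item[(1)] Let $Y$ be independent of $X$, with $\E\tr Y^2\le K$ and
$$\lim_{r\to0}\limsup_{N\to\infty}\,\sup_{B\in\HH}\PP\bigl(\dist(Y,B)<r\bigr)=0 .$$
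Then $X+Y$ has sine statistics.
\item[(2)] Suppose that the law of $X$ is invariant under conjugation by signed permutation matrices. Then $X+B$ has sine statistics for every deterministic sequence with $\|B\|\le K$ and $\liminf_N\tr(B-\tr B)^2>0$.
\end{itemize}
\end{cor}

We now turn to several-matrix models.

\begin{cor}\label{several}
\begin{itemize}
\item[(1)] Let $X,Y$ be random matrices with $\E\tr(X^2+Y^2)\le K$, where $Y$ is measurable with respect to a $\sigma$-field $\mathcal G$. Assume that the conditional law of $X$ given $\mathcal G$ has a $W^{1,1}$ density, that its Fisher information satisfies $\E\,\Phi(X|\mathcal G)\le K$, and that
\begin{equation}\label{nonscalar}
\lim_{r\to0}\limsup_{N\to\infty}\PP\bigl(\dist(Y,0)<r\bigr)=0 .
\end{equation}
Then every subsequence has a further subsequence along which $X+\theta Y$ has sine statistics for all $\theta\in\R$ outside a countable set. In particular, $\int_{-A}^A\Err_N(X+\theta Y)\,d\theta\to0$ for every $A$.
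\item[(2)] Let $d\ge2$. Assume that $(X_1,\ldots,X_d)$ has a density $p\in W^{1,1}(\HH^d)$ with
\begin{equation}\label{joint}
\E\sum_k\tr X_k^2\le K,\qquad\int\frac{|\nabla p|^2}{p}\le KN^3,
\end{equation}
and that $p$ is invariant under $SO(d)$ acting on the index $k$. Then each $X_k$ has sine statistics.
\end{itemize}
\end{cor}

We give two applications in which the interaction is singular. Let $\beta=2$, let $\Gamma_1,\ldots,\Gamma_d$ be Hermitian $n\times n$ matrices with $\Gamma_k\Gamma_l+\Gamma_l\Gamma_k=2\delta_{kl}$, and consider the Dirac operator
$$\mathcal D:=\sum_k\Gamma_k\otimes[X_k,\cdot\,]\qquad\text{on }\C^n\otimes M_N(\C).$$
We denote by $\det'\mathcal D^2$ the product of the nonzero eigenvalues of $\mathcal D^2$.

\begin{cor}\label{YM}
Let $d\ge2$, $g\ge0$, and let $n_f\ge0$ be an integer. Under the Yang--Mills measure with density proportional to
\begin{equation}\label{YMdensity}
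({\det}'\mathcal D^2)^{n_f}\exp\Bigl(-\frac N2\sum_k\Tr X_k^2+gN\sum_{k<l}\Tr[X_k,X_l]^2\Bigr),
\end{equation}
each $X_k$ has sine statistics.
\end{cor}

In matrix quantum mechanics, a state is a density matrix on $L^2(\HH^d;\mathcal F)$, where the Hilbert space $\mathcal F$ carries the fermions, if any. Consider a Hamiltonian
\begin{equation}\label{ham}
-\frac1{2N}\Delta+N\Tr V(X)+\mathcal Y(X),
\end{equation}
where $\tr V(X)\ge c\sum_k\tr X_k^2-C$, and $\mathcal Y(X)$ is a self-adjoint operator on $\mathcal F$ of norm at most $CN^2(1+\sum_k\tr X_k^2)^{1/2}$. This includes Yang--Mills quantum mechanics with a mass term for the bosons and a Yukawa coupling to adjoint fermions.

\begin{cor}\label{QM}
Let $d\ge2$, and let $(X_1,\ldots,X_d)$ have the position law of any state of energy at most $KN^2$ for \eqref{ham}. Then the conclusion of Corollary \ref{several}(1) holds for $X_1+\theta X_2$. If the position law is rotation invariant, each $X_k$ has sine statistics.
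\end{cor}

The state may be pure or mixed, and it need not be stationary.

\begin{rem}\label{sharp}
The exceptional sets cannot be removed. For $d=n=1$ the density \eqref{YMdensity} satisfies Hypothesis \ref{hypo} (see Section \ref{integrals}), and $\det'\mathcal D^2=\prod_{i<j}(\lambda_i-\lambda_j)^4$. The eigenvalues then form a Gaussian $\beta$-ensemble, whose bulk limit is $\Sine_{2+4n_f}$ \cite{VV}. For $n_f\ge1$, the source $B=0$ is thus exceptional, and Corollaries \ref{several}(2), \ref{YM} and \ref{QM} fail for one matrix.
\end{rem}

\begin{rem}
Our conclusions are less precise than those of \cite{FG,GHW} in the settings of those papers. We obtain no rate and nothing at the edge, and the convergence holds in measure with respect to the energy. In the absence of a symmetry, we do not decide whether one prescribed source is exceptional.
\end{rem}

\section{Study of the eigenvalue density}

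In this section $H$ satisfies Hypothesis \ref{hypo}. Its spectrum is almost surely simple. We set $R_z:=(H-z)^{-1}$ and, for real numbers $r=(r_i)$,
$$S_r(z):=\av_i\frac{r_i}{\lambda_i-z}.$$
Let $\Psi=\psi(m(z_1),\ldots,m(z_k))$, with $\psi$ smooth and $z_a$ in the upper half-plane $\C_+$. We put $z_{-a}:=\bar z_a$, and write $\partial_a\Psi$ and $\partial_{-a}\Psi$ for the Wirtinger derivatives with respect to $m(z_a)$ and its conjugate $m(z_{-a})$. Sums over $a$ run over $\pm1,\ldots,\pm k$.

\begin{lem}\label{loop}
For $z\notin\R$,
$$\E\Bigl[\Psi\Bigl(S_s(z)+m(z)^2+\Bigl(\frac2\beta-1\Bigr)\frac{m'(z)}N\Bigr)+\frac2{\beta N^2}\sum_a\partial_a\Psi\,\tr(R_{z_a}^2R_z)\Bigr]=0 .$$
\end{lem}

\begin{proof}
Apply \eqref{ibp}, extended by complex linearity, to $F=\Psi R_z$. We have
$$\operatorname{div}R_z=-\tfrac\beta2(\Tr R_z)^2-\bigl(1-\tfrac\beta2\bigr)\Tr R_z^2,\qquad\nabla m(w)=-\tfrac1NR_w^2 .$$
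Moreover $\E[\Psi\tr(\xi R_z)]=\E[\Psi S_s(z)]$, because $\Psi$ depends only on the spectrum.
\end{proof}

Norms $\|\cdot\|_q$ are taken with respect to $E$, along a horizontal line $z=E+\ii\eta$. By M. Riesz's theorem, $\|S_r\|_q\le C_q\|\Im S_r\|_q$ for $1<q<\infty$. By Cauchy--Schwarz, $|\Im S_r|^2\le\Im m\cdot\Im S_{r^2}$, and $\|\Im S_{r^2}\|_1=\pi\av_ir_i^2$. H\"older's inequality then gives
\begin{equation}\label{holder}
\|S_r\|_{3/2}\le C\,\|\Im m\|_3^{1/2}\,(\av_ir_i^2)^{1/2}.
\end{equation}
The next bound is a finite $N$ form of Voiculescu's formula for the free Fisher information of one variable \cite{V1,V2}.

\begin{lem}\label{L3}
For $c>0$ and $\eta\ge c/N$, we have $\E\|m(\cdot+\ii\eta)\|_3^3\le C(K,c)$.
\end{lem}

\begin{proof}
By Riesz's theorem it is enough to treat $\Im m$. Its $L^3$ norm decreases with $\eta$, while $\eta\Im m(E+\ii\eta)$ increases. So we may take $\eta=1/N$.

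Put $v:=\Im m(\cdot+\ii/N)$ and $W:=\E\|v\|_3^3$, which is finite. Apply Lemma \ref{loop} with $z=E+\ii/N$ and $\Psi=\overline{m(z)}$, take imaginary parts, and integrate in $E$. We have
$$\Im(\bar mm^2)\ge v^3,\qquad|m'|/N\le v,\qquad N^{-2}\int\tr|R_z|^3\,dE=2 .$$
Also $\|v\|_2^2\le\|v\|_1^{1/2}\|v\|_3^{3/2}$ and $\|v\|_1=\pi$. Using \eqref{holder} we get
$$W\le C\,\E\bigl[\|v\|_3\|S_s\|_{3/2}+\|v\|_2^2+1\bigr]\le C\sqrt{KW}+C. \qedhere$$
\end{proof}

We record two consequences. If $A$ is a union of intervals of length at least $1/N$, then
\begin{equation}\label{count}
\av_i\one_A(\lambda_i)\le C\int_A\Im m(E+\ii/N)\,dE\le C|A|^{2/3}\,\|m(\cdot+\ii/N)\|_3 .
\end{equation}
Next, let $\mu$ be a limit point in law of the spectral measures. By Fatou's lemma and monotone convergence, the Poisson integrals of $\mu$ are almost surely bounded in $L^3$. Hence $\mu$ is almost surely absolutely continuous.

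\section{Rotations of the eigenvectors: proof of Theorem \ref{bessel}}\label{rot}

\subsection{Reduction to an orthogonality estimate and strategy of the proof}

Fix $K$ and $r$. A pair $(H,H')$ is \emph{admissible} if both matrices satisfy Hypothesis \ref{hypo} and $B:=H'-H$ is deterministic, with $\dist(B,0)\ge r$. This notion is symmetric, and $H$ and $H'$ have the same score $\xi$.

We call $a=\sum_ia_iu_iu_i^*$ an \emph{$\ell$-centered function} of $H$ if the $a_i\in[-1,1]$ are measurable functions of the spectrum of $H$, and $\sum_{\lambda_i\in J}a_i=0$ for every dyadic interval $J$ of length $2^{-\ell}$.

\begin{lem}\label{orth}
For every $\gamma>0$ there are $\ell$ and $N_0$, depending only on $K,r,\gamma$, such that
$$|\E\tr(aa')|\le\gamma$$
whenever $N\ge N_0$, the pair $(H,H')$ is admissible, $a$ is an $\ell$-centered function of $H$, and $a'$ is a random matrix which commutes with $H'$ and has norm at most $1$.
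\end{lem}

\begin{proof}[Proof of Theorem \ref{bessel}]
The matrices $X+B_k$ form admissible pairs, with $4K$ in place of $K$. For $H=X+B_k$, let $\epsilon_i$ be the sign of $s_i-\bar s(\lambda_i)$, and let $\bar\epsilon_i$ be the mean of these signs over the eigenvalues in $J_\ell(\lambda_i)$. Then $a_i=(\epsilon_i-\bar\epsilon_i)/2$ defines an $\ell$-centered function $a^{(k)}$ of $H$, and
$$\E\tr(\xi a^{(k)})=\E\av_ia_is_i=\tfrac12\osc_\ell(X+B_k).$$
By Lemma \ref{orth}, $\E\tr(\frac1L\sum_ka^{(k)})^2\le\frac1L+\gamma$. We conclude by Cauchy--Schwarz.
\end{proof}

Lemma \ref{orth} will follow from the fact that a typical eigenvector of $H$ is spread over many energies of $H'$. Let $\nu_i$ be the spectral measure of $H'$ in the vector $u_i$. For a probability measure $\nu$ on $\R$, set
$$\alpha(\nu,\eta):=\sup_{y\in\R}\int\frac{\eta^2}{(t-y)^2+\eta^2}\,\nu(dt).$$
This quantity is weakly continuous in $\nu$. As $\eta\downarrow0$ it decreases to the mass of the largest atom of $\nu$.

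\begin{prop}\label{spread}
For every $\gamma>0$ there are $\eta>0$ and $N_0$, depending only on $K,r,\gamma$, such that $\E\av_i\alpha(\nu_i,\eta)\le\gamma$ for every admissible pair with $N\ge N_0$.
\end{prop}

In Section \ref{formula} we establish an integration by parts formula, and in Section \ref{prooforth} we deduce Lemma \ref{orth} from Proposition \ref{spread}. To prove the proposition we pass to the limit $N\to\infty$. We show in Section \ref{atoms} that an atom of a limiting measure $\nu$ must have mass one, and in Section \ref{dirac} that it cannot.

\subsection{The rotation formula}\label{formula}

Write $H=U\Lambda U^*$, where $U$ has columns $u_i$. Given $\Lambda$, we may take $U$ to have density proportional to $p(U\Lambda U^*)$ with respect to the Haar measure. Entries of matrices are taken in this basis: $c_{ik}:=u_i^*cu_k$.

Fix an index $i$. Let $k\ne i$, and let $q=1$ if $\beta=1$ and $q\in\{1,\ii\}$ if $\beta=2$. Let $D=D_{k,q}$ be the vector field on the group defined by $Du_i=qu_k$ and $Du_k=-\bar qu_i$, the other columns being fixed. It generates right translations, so it preserves the Haar measure. With $T=T_{k,q}:=qu_ku_i^*+\bar qu_iu_k^*$ we have
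\begin{equation}\label{rules}
D(u_iu_i^*)=T=-D(u_ku_k^*),\qquad DH=(\lambda_i-\lambda_k)T,\qquad DT=2(u_ku_k^*-u_iu_i^*).
\end{equation}
Let $J$ be an interval of bounded length which depends only on $\Lambda$. We write $k\in J$ for ``$k\ne i$ and $\lambda_k\in J$'', and set
$$w_i:=\sum_{k\in J}(\lambda_i-\lambda_k)\,\xi_{ki}\,u_k .$$

\begin{lem}\label{rotation}
Let $\phi(U,\Lambda)$ be a scalar and $c(U,\Lambda)$ a matrix. Assume that both are smooth in $U$, that they and their derivatives $D_{k,q}$, $k\in J$, are bounded on $\{\lambda_i\in J\}$, and that $\phi=0$ when $\lambda_i\notin J$. Set
$$\mathcal E:=\frac1N\sum_{k\in J}\Bigl(c_{ii}-c_{kk}-\frac1{2\beta}\sum_q\Tr(T\,Dc)\Bigr).$$
Then
$$\Bigl|\E[\phi\,\mathcal E]+\frac12\E\bigl[\phi\,(u_i^*cw_i+w_i^*cu_i)\bigr]\Bigr|\le\frac2N\,\E\Bigl[\|c\|\Bigl(\sum_{k\in J,\,q}|D\phi|^2\Bigr)^{1/2}\Bigr].$$
\end{lem}

\begin{proof}
For almost every $\Lambda$, the function $U\mapsto p(U\Lambda U^*)$ belongs to $W^{1,1}$ of the group, and $Dp=-\frac{\beta N}2(\lambda_i-\lambda_k)\Tr(T\xi)\,p$. Integrating $D(\phi\Tr(Tc))$ by parts and using \eqref{rules}, we get
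$$\E\Bigl[\phi\bigl(2c_{kk}-2c_{ii}+\Tr(T\,Dc)\bigr)+D\phi\,\Tr(Tc)\,\Big|\,\Lambda\Bigr]=\frac{\beta N}2(\lambda_i-\lambda_k)\,\E\bigl[\phi\Tr(Tc)\Tr(T\xi)\,\big|\,\Lambda\bigr].$$
For both values of $\beta$,
$$\sum_q\Tr(Tc)\Tr(T\xi)=2(c_{ik}\xi_{ki}+\xi_{ik}c_{ki}),\qquad\sum_{k,q}|\Tr(Tc)|^2\le8\|c\|^2 .$$
It remains to sum over $k\in J$ and $q$, and to divide by $-2\beta N$.
\end{proof}

When $J=J_j(\lambda_i)$ we write $w_{j,i}$ for $w_i$. Two eigenvalues at distance $x$ share a dyadic interval of length $2^{-j}$ only if $2^{-j}>x$, and $\sum_{j:\,2^{-j}>x}4^jx^2\le4/3$. Therefore
\begin{equation}\label{scales}
\sum_{j\ge0}4^j\,\E\av_i|w_{j,i}|^2\le\frac43\,\E\tr\xi^2\le\frac43K .
\end{equation}
Thus the term involving the score in Lemma \ref{rotation} is small at most scales.

\subsection{Proof of Lemma \ref{orth}}\label{prooforth}

For $\eta>0$ define
$$\mathcal P(b):=\frac\eta2\int_\R e^{-\eta|t|}\,e^{\ii tH'}b\,e^{-\ii tH'}\,dt .$$
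Let $y_l$ be the eigenvalues of $H'$. In its eigenbasis, $\mathcal P$ multiplies the entry $(l,l')$ by $\kappa(y_l-y_{l'})$, where $\kappa(y)=\eta^2/(y^2+\eta^2)$. The matrix $a'$ is diagonal in this basis, $\kappa\ge0$ and $\kappa(0)=1$. Hence
\begin{equation}\label{cs}
|\E\tr(aa')|^2\le\E\tr(ac),\qquad\text{where }c:=\mathcal P(a),\quad\|c\|\le1 .
\end{equation}

By \eqref{scales} there is $j\in(\ell/2,\ell]$ with $4^j\E\av_i|w_{j,i}|^2\le3K/\ell$. Put $\delta:=2^{-j}$, and let $n_i$ be the number of eigenvalues in $J_j(\lambda_i)$. Fix $A\ge1$, and call $i$ \emph{light} if $n_i<A^{-3}\delta N$. The interval $[-A,A]$ meets at most $4A/\delta$ dyadic intervals of length $\delta$. So the expected proportion of light indices is at most $(4+K)A^{-2}$.

We apply Lemma \ref{rotation} with $J=J_j(\lambda_i)$. We take $\phi=0$ if $i$ is light, and $\phi=a_iN/n_i$ otherwise. Then $D\phi=0$ and $|\phi|\le A^3/\delta$. By \eqref{rules},
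$$Dc=(a_i-a_k)\,\mathcal P(T)+(D\mathcal P)(a).$$
Since $B$ is fixed, $\|DH'\|\le\delta$, and Duhamel's formula gives $\|(D\mathcal P)(a)\|\le2\delta/\eta$. Expanding in the eigenbasis of $H'$, we also have
$$0\le\Tr\bigl(T\,\mathcal P(T)\bigr)\le4\iint\kappa(y-y')\,\nu_i(dy)\,\nu_k(dy')\le4\alpha(\nu_i,\eta).$$
As $T$ has trace norm $2$, it follows that $|\Tr(T\,Dc)|\le8\alpha(\nu_i,\eta)+4\delta/\eta$.

We now average the conclusion of Lemma \ref{rotation} over $i$. Since $j\le\ell$, the $a_i$ sum to zero on each dyadic interval of length $\delta$. So the terms $c_{ii}-c_{kk}$ contribute exactly $\frac1N\sum_{i\text{ not light}}a_ic_{ii}$. We obtain
$$\E\tr(ac)\le\frac{4+K}{A^2}+4\,\E\av_i\alpha(\nu_i,\eta)+\frac{2^{1-\ell/2}}\eta+A^3\sqrt{\frac{3K}\ell}.$$
Choose $A$ large, then $\eta$ and $N_0$ by Proposition \ref{spread}, and finally $\ell$ large. By \eqref{cs}, this proves the lemma. \qed

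\subsection{Atoms have full mass}\label{atoms}

We prove Proposition \ref{spread} by contradiction. If it fails, the monotonicity of $\alpha$ gives a sequence of admissible pairs, with $N\to\infty$, such that
\begin{equation}\label{absurd}
\liminf_N\E\av_i\alpha(\nu_i,\eta)\ge\gamma\qquad\text{for every }\eta>0 .
\end{equation}
Let $\mm_N:=\av_i\delta_{(\lambda_i,\nu_i)}$, a random probability measure on pairs $(x,\nu)$. Define $\mm_N'$ in the same way with $H$ and $H'$ exchanged. These measures are tight, by the second moment bounds. We pass to a subsequence along which $(\mm_N,\mm_N')$ converges in law to $(\mm,\mm')$.

The first marginals $\mu,\mu'$ of $\mm,\mm'$ are limits of spectral measures, so they are almost surely absolutely continuous. Let $u_l'$ be the eigenvectors of $H'$. Passing to the limit in $\frac1N\sum_{i,l}|u_i^*u_l'|^2\delta_{(\lambda_i,y_l)}$, we obtain a measure on $\R^2$ with marginals $\mu$ and $\mu'$:
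\begin{equation}\label{coupling}
\mathcal J:=\int\delta_x\otimes\nu\ d\mm(x,\nu)=\int\nu\otimes\delta_y\ d\mm'(y,\nu).
\end{equation}

\begin{lem}\label{zeroone}
Almost surely, for $\mm$-almost every $(x,\nu)$, either $\nu$ has no atom or $\nu$ is a Dirac mass.
\end{lem}

\begin{proof}
\emph{Step 1: a local subordination equation.} Let $h_\nu(z):=\int\nu(dt)/(t-z)$, and set
$$\mathcal E_j(x,\nu;z):=\int_{x'\in J_j(x)}\bigl[h_\nu-h_{\nu'}+(x-x')\,h_\nu h_{\nu'}\bigr](z)\ d\mm(x',\nu'),$$
$$e_j(x,\nu):=2^j\int_\R\bigl|\mathcal E_j(x,\nu;y+\ii2^{-j})\bigr|^2dy .$$
The bracket vanishes identically if $h_\nu(z)=1/(x-\omega(z))$ for a common function $\omega$. We claim that
\begin{equation}\label{carleson}
\E\int\sum_{j\ge0}e_j\,d\mm\le\frac{4\pi}3K .
\end{equation}

Fix $j$ and $z$, and take $J=J_j(\lambda_i)$ and $c=(H'-z)^{-1}$ in Lemma \ref{rotation}. Then $Dc=-(\lambda_i-\lambda_k)\,cTc$ and
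$$\Tr(TcTc)=2c_{ii}c_{kk}+q^2c_{ik}^2+\bar q^2c_{ki}^2 .$$
Since $\sum_k(|c_{ik}|^2+|c_{ki}|^2)\le2\|c\|^2$, the quantity $\mathcal E$ of that lemma differs by $O(1/N)$ from
$$\mathcal E^{(i)}:=\frac1N\sum_{k\in J}\bigl[c_{ii}-c_{kk}+(\lambda_i-\lambda_k)\,c_{ii}c_{kk}\bigr].$$
Here and below the constants depend on $z$. We choose $\phi=\overline{\mathcal E^{(i)}}$. We have $|Dc_{ii}|\le C(|c_{ik}|+|c_{ki}|)$, and $|D\av_l\theta_lc_{ll}|\le C/N$ for any coefficients $|\theta_l|\le1$ depending only on $\Lambda$. Hence $\sum_{k,q}|D\phi|^2\le C$. Since $c$ is normal, Lemma \ref{rotation} and Cauchy--Schwarz give
\begin{equation}\label{pointwise}
\E\av_i|\mathcal E^{(i)}|^2\le\E\av_i|w_{j,i}|^2\,|cu_i|^2+O(1/N).
\end{equation}

Now $\av_i|\mathcal E^{(i)}|^2$ is the integral against $\mm_N^{\otimes3}$ of a bounded function which is continuous away from the dyadic grid. So the left side of \eqref{pointwise} converges to $\E\int|\mathcal E_j(\cdot\,;z)|^2d\mm$. For $z=y+\ii2^{-j}$ we have $\int|cu_i|^2dy=\pi2^j$. Thus \eqref{carleson} follows from Fatou's lemma and \eqref{scales}. By symmetry it also holds for $\mm'$.

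\emph{Step 2: choice of a point.} Fix a realization for which $\mu$ and $\mu'$ are absolutely continuous, and for which the integral in \eqref{carleson} and its analogue for $\mm'$ are finite. Call $x$ \emph{good} for $\mm$ if it is not a dyadic rational, if it is a Lebesgue point of the density of $\mu$ with a positive value, and if
\begin{equation}\label{good}
2^j\int_{x'\in J_j(x)}e_j(x',\nu')\,d\mm(x',\nu')\longrightarrow0\qquad\text{as }j\to\infty .
\end{equation}
The sum over $j$ of the left sides has Lebesgue integral $\int\sum_je_j\,d\mm<\infty$. Hence $\mu$-almost every $x$ is good. Likewise $\mu'$-almost every $y$ is good for $\mm'$.

By \eqref{coupling}, $\mm$-almost every $(x,\nu)$ therefore has the following properties: $x$ is good, $e_j(x,\nu)\to0$, and $\nu$ is carried by the good points of $\mm'$. Fix such a pair, and suppose that $\nu(\{y\})=w>0$. We shall prove that $w=1$. Let $\rho,\rho'>0$ be the densities of $\mu$ at $x$ and of $\mu'$ at $y$.

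\emph{Step 3: blow-up.} With $\delta=2^{-j}$, use the coordinates $(x+\delta\sigma,y+\delta\tau)$ on $\R^2$, and let $\mathcal J_j$ be the measure $\delta^{-1}\mathcal J$ in these coordinates. Its marginals converge vaguely to $\rho\,d\sigma$ and $\rho'\,d\tau$.

Since $x$ is not a dyadic rational, it lies in the middle half of $J_j(x)$ for infinitely many $j$. Along a subsequence of these, $\mathcal J_j$ converges vaguely to a measure $\mathcal J_\infty$, and the rescaled intervals $J_j(x)$ and $J_j(y)$ converge to closed unit intervals $J_\infty$ and $J_\infty'$. Both contain $0$, which is interior to $J_\infty$. We may write
$$\mathcal J_\infty=\rho\,d\sigma\,p_\sigma(d\tau)=\rho'\,d\tau\,p_\tau'(d\sigma),$$
where $p_\sigma$ and $p_\tau'$ have mass at most one.

For $u\in\C_+$ and $k=0,1$, set
$$M_k(u):=\int_{J_\infty\times\R}\frac{\sigma^k}{\tau-u}\,d\mathcal J_\infty .$$
Define $M_k^j(u)$ in the same way from $\mathcal J_j$ and the rescaled $J_j(x)$. The strips have bounded mass and the integrand vanishes at infinity, so $M_k^j\to M_k$. For $x'=x+\delta\sigma\in J_j(x)$ and $z=y+\delta u$, the definition of $\mathcal E_j$ reads
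\begin{equation}\label{rescaled}
\mathcal E_j(x',\nu';z)=\delta h_{\nu'}(z)\Bigl(\frac{\mu(J_j(x))}\delta-M_1^j(u)+\sigma M_0^j(u)\Bigr)-M_0^j(u).
\end{equation}

We pass to the limit in \eqref{rescaled} in two ways. First take $(x',\nu')=(x,\nu)$. Then $\sigma=0$ and $\delta h_\nu(z)\to-w/u$. Since $e_j(x,\nu)\to0$, the left side tends to zero in $L^2$ of the line $\Im u=1$. By analyticity,
\begin{equation}\label{marked}
-\frac wu\,(\rho-M_1)=M_0\qquad\text{on }\C_+ .
\end{equation}
Next, multiply \eqref{rescaled} by a continuous function of $\sigma$, and integrate against $\delta^{-1}\mm$ over $x'\in J_j(x)$. By \eqref{good} and Cauchy--Schwarz, the left side again tends to zero in $L^2$ of that line. Hence
\begin{equation}\label{typical}
h_{p_\sigma}(u)\,(\rho-M_1+\sigma M_0)=M_0\qquad\text{on }\C_+,\text{ for almost every }\sigma\in J_\infty .
\end{equation}

If $M_0$ vanished at some point, its imaginary part would show that the strip has no mass. Then $M_1=0$, which contradicts \eqref{marked}. So we can substitute \eqref{marked} into \eqref{typical} and divide by $M_0$. This gives $h_{p_\sigma}(u)=w/(w\sigma-u)$, that is,
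\begin{equation}\label{line}
p_\sigma=w\,\delta_{w\sigma}\qquad\text{for almost every }\sigma\in J_\infty .
\end{equation}

\emph{Step 4: exchanging the two matrices.} Let $J''$ be the interior of $J_\infty'\cap wJ_\infty$, which is a nonempty interval. By \eqref{line}, for almost every $\tau\in J''$ the restriction of $p_\tau'$ to $J_\infty$ is $(\rho/\rho')\,\delta_{\tau/w}$. In particular the strip $\R\times J_\infty'$ has positive mass.

Since $y$ is good for $\mm'$, the analogue of \eqref{typical} holds in this strip, and its right side does not vanish. Hence there is a holomorphic function $\omega$ on $\C_+$ such that
$$h_{p_\tau'}(u)=\frac1{\tau-\omega(u)}\qquad\text{for almost every }\tau\in J_\infty'.$$
Using this for one value of $\tau\in J''$, we see that $\omega$ extends meromorphically across the interior of $J_\infty$. For almost every $\tau\in J''$ the left side has a pole at $\tau/w$, so that $\omega(\tau/w)=\tau$. By the identity theorem, $\omega(u)=wu$. Therefore $p_\tau'=w^{-1}\delta_{\tau/w}$. This measure has mass at most one, and so $w=1$.
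\end{proof}

\subsection{Getting rid of the Dirac masses}\label{dirac}

So far we have not used that $\dist(B,0)\ge r$.

\begin{lem}\label{nodirac}
Almost surely, for $\mm$-almost every $(x,\nu)$, the measure $\nu$ is not a Dirac mass.
\end{lem}

\begin{proof}
Let $g:=(B-\ii)^{-1}$ and $v(\zeta):=\Im\zeta-|\zeta|^2$. The numerical range of $g$ lies in the disc $|\zeta-\ii/2|\le1/2$. On this disc $v$ is nonnegative and $1$-Lipschitz, and it vanishes at the points $(b-\ii)^{-1}$, $b\in\R$. Since $g$ is normal and $g^*g=\Im g$,
$$v(g_{ii})=|(g-g_{ii})u_i|^2=|(g-g_{ii})^*u_i|^2,\qquad v(\tr g)=\tr|g-\tr g|^2 .$$
The conditions $\tr B^2\le4K$ and $\dist(B,0)\ge r$ confine the spectral measure of $B$ to a weakly compact set which contains no Dirac mass. Hence $v(\tr g)\ge v_0$ for some $v_0=v_0(K,r)>0$.

We first show that few $u_i$ are almost eigenvectors of $B$:
\begin{equation}\label{few}
\lim_{t\to0}\limsup_N\E\av_i\one\{v(g_{ii})\le t\}=0 .
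\end{equation}
Let $t\le v_0/4$, and let $\chi$ be a smooth function on $[0,\infty)$ with $\one_{[0,t]}\le\chi\le\one_{[0,2t]}$. Apply Lemma \ref{rotation} with $J=[-A,A]$ and $c=g$. Then $Dc=0$, so $\mathcal E=\frac1N\sum_{k\in J}(g_{ii}-g_{kk})$ and $|\mathcal E|\le1$. Take $\phi=\one_J(\lambda_i)\,\chi(v(g_{ii}))\,\bar{\mathcal E}$. As $Dg_{ii}=\Tr(Tg)=-Dg_{kk}$, the sum $\sum_{k,q}|D\phi|^2$ is bounded uniformly in $N$.

Since $w_i\perp u_i$, we may replace $g$ by $g-g_{ii}$ in $u_i^*gw_i+w_i^*gu_i$. Also $|w_i|\le2A|\xi u_i|$ when $\lambda_i\in J$. We obtain
$$\E\av_i\one_J(\lambda_i)\,\chi(v(g_{ii}))\,|\mathcal E|^2\le2A\sqrt{2Kt}+O(1/N).$$
If $v(g_{ii})\le2t$, then $|g_{ii}-\tr g|\ge v_0/2$, and so $|\mathcal E|\ge v_0/2-\av_k\one\{|\lambda_k|>A\}$. By Markov's inequality, the upper limit in \eqref{few} is thus at most $C(K,r)(A^{-2}+A\sqrt t)$. This proves \eqref{few}.

Now let $A\ge2$, $\eta=A^{-10}$ and $Q:=\one\{|H'|>A^4\}$. We have $\E\av_i|H'u_i|^2\le K$ and $\E\av_i|Qg^*u_i|^2\le\E\tr Q\le KA^{-8}$. So, apart from an expected proportion at most $2KA^{-2}$ of the indices,
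$$|H'u_i|\le A\qquad\text{and}\qquad|Qg^*u_i|\le A^{-2}.$$
Consider such an index, and suppose that $\alpha(\nu_i,\eta)>1-\eta$. There is then $y$ such that $\nu_i$ gives mass at most $2\eta$ to the complement of $[y-\sqrt\eta,y+\sqrt\eta]$, and necessarily $|y|\le3A$. Put $b:=y-\lambda_i$. The vector $e:=(H'-y)u_i=(B-b)u_i$ satisfies
$$|e|\le4A,\qquad|(1-Q)e|\le6A^4\sqrt\eta .$$
By the resolvent identity,
$$v(g_{ii})\le\bigl|g_{ii}-(b-\ii)^{-1}\bigr|\le|u_i^*ge|\le|(1-Q)e|+|Qg^*u_i|\,|e|\le10/A .$$
Together with \eqref{few}, this shows that
$$\limsup_N\E\av_i\one\bigl\{\alpha(\nu_i,A^{-10})>1-A^{-10}\bigr\}\longrightarrow0\qquad\text{as }A\to\infty .$$
The condition in braces defines an open set of measures which contains all Dirac masses. The lemma follows.
\end{proof}

By Lemmas \ref{zeroone} and \ref{nodirac}, $\E\int\alpha(\nu,\eta)\,d\mm\to0$ as $\eta\to0$. This contradicts \eqref{absurd}, and completes the proofs of Proposition \ref{spread} and Theorem \ref{bessel}.

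\section{Universality results}\label{univ}

A Nevanlinna function is a holomorphic map $M:\C_+\to\C_+\cup\R$, extended by $M(\bar u)=\overline{M(u)}$. It is \emph{particle-generated} if the measure in its integral representation is a locally finite sum of unit point masses, possibly repeated. We write
$$Q_M(w,u):=\partial_w\,\frac{M(w)-M(u)}{w-u},$$
extended holomorphically to $w=u$. By the Schwarz--Pick lemma and Cauchy's estimates,
\begin{equation}\label{pick}
|M(w)|+|M'(w)|+|Q_M(w,u)|\le C\,|M(u)|
\end{equation}
for $u,w$ in a compact subset of $\C\setminus\R$. We shall use the following result.

\begin{thm}[Bourgade--Huang {\cite[Theorem 1.5]{BH}}]\label{BHthm}
Let $\beta>0$ be rational, and let $G$ be a random particle-generated Nevanlinna function whose values have moments of all orders. Assume that, for all $k\ge0$ and $u,u_1,\ldots,u_k\in\C\setminus\R$,
$$\E\Bigl[\Bigl(G(u)^2+1+\Bigl(\frac2\beta-1\Bigr)G'(u)\Bigr)\prod_{a=1}^kG(u_a)+\frac2\beta\sum_{a=1}^kQ_G(u_a,u)\prod_{b\ne a}G(u_b)\Bigr]=0 .$$
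Then the poles of $G$ have the law of $\Sine_\beta(1/\pi)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{crit}]
If the statement fails, there are matrices $H$ and levels $\ell=\ell_N$, along a sequence $N\to\infty$, such that
$$\osc_\ell(H)\to0,\qquad\eta:=\eta_N\le2^{-4\ell},\qquad\Err_N(H)>\varepsilon .$$

\emph{Step 1: a random energy.} Split $I$ according to the sign of the difference in the definition of $\Err_N(H)$. One of the two parts contributes at least $\varepsilon/2$, so its measure is bounded below. Let $E$ be uniform on this part and independent of $H$. From now on $\E$ includes the average over $E$, whose density is bounded uniformly in $N$. Then
\begin{equation}\label{contra}
\liminf_N\bigl|\E f(\rho_H(E),\Pi_H(E))-\E\bar f(\rho_H(E))\bigr|>0 .
\end{equation}
Set $z_0:=E+\ii\eta$, $m_0:=m(z_0)$ and $M(u):=m(E+u/N)$. The function $M$ is the Stieltjes transform of $\Pi_H(E)$. By Lemma \ref{L3}, $m_0$ and each $M(u)$ are bounded in $L^3$. Below, $o(1)$ denotes a random variable which tends to zero in $L^1$.

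\emph{Step 2: the force term is affine.} We claim that there are real random variables $b,c$ such that, for each fixed $u\notin\R$,
\begin{equation}\label{affine}
S_s(E+u/N)=bM(u)+c+o(1),\qquad S_s(z_0)=bm_0+c+o(1).
\end{equation}

Let $p_N$ be the expected proportion of eigenvalues within distance $\sqrt\eta$ of $2^{-\ell}\mathbb Z$. By \eqref{count}, $p_N\le C(A\eta^{1/4})^{2/3}+KA^{-2}$ for every $A\ge1$, so $p_N\to0$. Choose $\tau=\tau_N\to\infty$ with $\tau^2p_N\to0$ and $\tau\le\eta^{-1/4}$.

Truncate $\bar s$ at $\pm\tau$, and convolve it with the uniform density on $[-\sqrt\eta,\sqrt\eta]$. We obtain a random function $V$ with $|V|\le\tau$ and Lipschitz constant at most $\tau/\sqrt\eta$. The remainders $r_i:=s_i-V(\lambda_i)$ satisfy
$$\E\av_i|r_i|\le\osc_\ell(H)+K/\tau+2\tau p_N\to0,\qquad\E\av_ir_i^2\le C .$$
On each of the two horizontal lines under consideration, $\Im S_r$ therefore tends to zero in $L^1(dE\,d\PP)$. By \eqref{holder} and Lemma \ref{L3}, it is bounded in $L^{3/2}(dE\,d\PP)$. By interpolation and Riesz's theorem, $S_r\to0$ in $L^{5/4}(dE\,d\PP)$.

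Now write
$$S_s(z)=S_r(z)+V(E)\,m(z)+Z(z),\qquad Z(z):=\av_i\frac{V(\lambda_i)-V(E)}{\lambda_i-z}.$$
Integrating in $E$ one eigenvalue at a time, we find
\begin{align*}
\int_\R\Bigl(|Z(E+u/N)-Z(z_0)|+|\Im Z(z_0)|\Bigr)dE&\le C_u\,\eta\int_\R\min\Bigl(\frac\tau{\sqrt\eta},\frac{2\tau}{|x|}\Bigr)\frac{dx}{|x-\ii\eta|}\\
&\le C_u\,\tau\sqrt\eta\,\log\frac1\eta ,
\end{align*}
which tends to zero. This proves \eqref{affine} with $b=V(E)$ and $c=\Re Z(z_0)$.

\emph{Step 3: identification of the coefficients.} A \emph{test function} is a random variable
$$\Psi=\psi\bigl(m_0,M(u_1),\ldots,M(u_k)\bigr),\qquad\psi\in C_c^\infty(\C_+\times\C^k),\quad u_a\in\C_+ .$$
We set $u_{-a}:=\bar u_a$. When Lemma \ref{loop} is applied to $\Psi$, any term $N^{-2}\tr(R_{z_a}^2R_z)$ in which one resolvent is taken at $z_0$ or $\bar z_0$ is $o(1)$. Indeed, this resolvent has norm at most $1/\eta=o(N)$, and the two others are bounded by Cauchy--Schwarz and the identity $\tr|R_z|^2=\Im m(z)/\Im z$. Similarly $m'(z_0)/N=o(1)$.

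Taking $z=z_0$ in Lemma \ref{loop} and using \eqref{affine}, we get
\begin{equation}\label{meso}
\E\bigl[\Psi\,(m_0^2+bm_0+c)\bigr]\to0 .
\end{equation}
The class of test functions is stable under multiplication by smooth functions of its variables. For real $\Psi$, apply \eqref{meso} to $\Psi/\Im m_0$ and take imaginary parts. Then insert the result back into \eqref{meso}. This gives, for all test functions,
$$\E\bigl[\Psi\,(b+2\Re m_0)\bigr]\to0,\qquad\E\bigl[\Psi\,(c-|m_0|^2)\bigr]\to0 .$$
Let $u$ be one of the $u_{\pm a}$, so that $\Psi M(u)$ is again a test function. Lemma \ref{loop} with $z=E+u/N$ now yields
\begin{equation}\label{micro}
\E\Bigl[\Psi\Bigl((M(u)-\Re m_0)^2+(\Im m_0)^2+\Bigl(\frac2\beta-1\Bigr)M'(u)\Bigr)+\frac2\beta\sum_a\partial_a\Psi\,Q_M(u_a,u)\Bigr]\to0,
\end{equation}
where the derivatives are taken with respect to the variables $M(u_a)$, $a=\pm1,\ldots,\pm k$.

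\emph{Step 4: the limit.} By \eqref{pick}, the pairs $(m_0,M)$ are tight for locally uniform convergence. We pass to a limit in law and keep the same notation. Locally uniform convergence of Nevanlinna functions implies vague convergence of their measures. So the limit $M$ is particle-generated, and $\Pi_H(E)$ converges jointly to its measure $\Pi$. By \eqref{pick} again, the integrand in \eqref{micro} is bounded and continuous, so \eqref{micro} becomes an equality.

Condition on $m_0$, with $y:=\Im m_0>0$, and set
$$G(u):=\frac{M(u/y)-\Re m_0}{y}.$$
We use a countable dense family of functions $\psi$ and points $u_a$. For almost every such $m_0$, the function $G$ then satisfies the assumptions of Lemma \ref{moments} in the Appendix. By that lemma and Theorem \ref{BHthm}, the conditional law of $\Pi$ is $\Sine_\beta(y/\pi)$.

It remains to treat the event $\Im m_0=0$. Let $I'$ be an interval of length $\eta$. Comparing the contributions of each eigenvalue, we have
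$$\int_{I'}\Im m(E+\ii/N)\,dE\le C\eta\,\min_{E\in I'}\Im m(E+\ii\eta).$$
Covering $I$ by such intervals gives $\E[\one\{\Im m_0<t\}\Im M(\ii)]\le Ct$ for all $t>0$. This bound passes to the limit. Hence $\Im M(\ii)=0$, and $\Pi$ is empty, on the event $\Im m_0=0$.

We have shown that, given $\rho=\Im m_0/\pi$, the process $\Pi$ has the law of $\Sine_\beta(\rho)$. Since $f$ and $\bar f$ are bounded and continuous, this contradicts \eqref{contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The matrices $X+B$ satisfy Hypothesis \ref{hypo} with constant $4K$. Let $\varepsilon'$ be given by Theorem \ref{crit} for this constant, and choose $L$ with $2\sqrt{2K/L}\le\varepsilon'$. Given $r$, take $\ell$ from Theorem \ref{bessel} with $\gamma=1/L$.

For large $N$, among any $L$ sources at mutual distance at least $r$, one satisfies $\osc_\ell(X+B)\le\varepsilon'$, and hence $\Err_N(X+B)\le\varepsilon$. For the covering statement, take a maximal $r$-separated family of exceptional sources.
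\end{proof}

\begin{proof}[Proof of Corollary \ref{source}]
(1) The quantity $\Err_N(H)$ is convex in the law of $H$, and it is at most $C:=2|I|\,\|f\|_\infty$. Apply Theorem \ref{main} with a constant $K'\ge K$, and condition on $Y$. For large $N$,
$$\Err_N(X+Y)\le\varepsilon+CK/K'+CL\,\sup_B\PP\bigl(\dist(Y,B)<r\bigr).$$
Since $L$ does not depend on $r$, we can let $N\to\infty$, then $r\to0$, then $K'\to\infty$ and $\varepsilon\to0$.

(2) Let $B^\circ:=B-\tr B$. Let $O$ be a uniform signed permutation matrix, with permutation $\pi$ and signs $\epsilon_a$. In the standard basis,
$$\tr(B^\circ OB^\circ O^{\mathsf T})=\frac1N\sum_{a,b}\epsilon_a\epsilon_b\,B^\circ_{ab}\,B^\circ_{\pi(b)\pi(a)}.$$
The diagonal and off-diagonal parts of this sum both have mean zero and variance $O(1/N)$. So, with probability tending to one, the traceless matrix $B-OBO^{\mathsf T}$ has second moment bounded below. Its norm is at most $2K$, and therefore $\dist(B,OBO^{\mathsf T})\ge r$ for a fixed $r>0$.

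For every $L$ and all large $N$, we thus find $L$ conjugates of $B$ at mutual distance at least $r$. They all give the same law for the spectrum, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{several}]
(1) Let $H=X+\theta Y$, and let $\xi$ be the conditional score of $X$. The score of $H$ is $\E[\xi|H]$. By Jensen's inequality, $\Phi(H)\le K$ and $\osc_\ell(H)\le\E\osc_\ell(H|\mathcal G)$.

Fix $A\ge1$ and $\varepsilon>0$. For $K'$ large and $r'$ small, the event
$$\Phi(X|\mathcal G)\le K',\qquad\E[\tr X^2|\mathcal G]\le K',\qquad A^2\tr Y^2\le K',\qquad\dist(Y,0)\ge r'$$
has probability at least $1-\varepsilon^2/(4K)$ for large $N$. By Cauchy--Schwarz, its complement contributes at most $\varepsilon/2$ to $\E\osc_\ell(H|\mathcal G)$. On this event $\dist(\theta Y,\theta'Y)\ge r'\min(|\theta-\theta'|,1)$, so Theorem \ref{bessel} applies conditionally on $\mathcal G$.

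We obtain $L=L(A,\varepsilon)$ with the following property. For every $r>0$ there is $\ell$ such that, for large $N$, the set
$$\{\theta\in[-A,A]:\ \osc_\ell(X+\theta Y)>\varepsilon\}$$
is covered by $L$ intervals of length $2r$.

By a diagonal argument, extract a subsequence along which the centers of these intervals converge, for all rational $A,\varepsilon,r$. Let $\Theta(A,\varepsilon)$ be the set of $\theta\in[-A,A]$ such that $\limsup_N\osc_\ell(X+\theta Y)>\varepsilon$ for every $\ell$. It is covered by $L$ closed intervals of length $2r$ for every rational $r$, so it has at most $L$ points. Outside the countable union of these sets, Theorem \ref{crit} shows that $X+\theta Y$ has sine statistics. The last assertion follows by bounded convergence.

(2) We apply (1) with $X=X_1$, $Y=X_2$ and $\mathcal G=\sigma(X_2,\ldots,X_d)$. By \eqref{joint}, $\E\,\Phi(X_1|\mathcal G)\le4K$ and $\Phi(X_2)\le4K$. Condition \eqref{nonscalar} follows from \eqref{count} and Lemma \ref{L3} applied to $X_2$.

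By rotation invariance, $X_1+\theta X_2$ has the law of $\sqrt{1+\theta^2}\,X_k$. One non-exceptional value of $\theta$ therefore shows that $X_k$ has sine statistics along a further subsequence of any subsequence, hence along the whole sequence.
\end{proof}

\section{Matrix integrals with fermions}\label{integrals}

In this section we prove Corollary \ref{YM} by checking the assumptions of Corollary \ref{several}(2). The bounds hold for all $d\ge1$, as needed in Remark \ref{sharp}.

The density \eqref{YMdensity} is rotation invariant, because a rotation of the $X_k$ conjugates $\mathcal D$ by an element of the spin group.

Let $R\le nN^2$ be the maximal rank of $\mathcal D$. By the Cauchy--Binet formula, $\det'\mathcal D^2$ is almost everywhere the sum of the squared moduli of the $R\times R$ minors of $\mathcal D$. So the density is $p\propto|P|^2e^{-W}$, where $-W$ is the exponent in \eqref{YMdensity}, and $P$ is a vector of homogeneous polynomials of degree $n_fR$. The integral of $\operatorname{div}(Xp)$ vanishes. By Euler's identity,
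\begin{equation}\label{virial}
N\,\E\sum_k\Tr X_k^2\le\E[X\cdot\nabla W]=dN^2+2n_fR\le CN^2 .
\end{equation}

The gradient of $\log|P|$ is unbounded. We control it through the degree of $P$.

\begin{lem}\label{hermite}
Let $p\propto|P|^2e^{-W}$ be a probability density on $\R^M$. Assume that $P$ is a vector of polynomials of degree at most $k$, and that $W$ is a quadratic polynomial with $0<\operatorname{Hess}W\le h$. Then $\int|\nabla p|^2/p\le h(2M+4k)$.
\end{lem}

\begin{proof}
By an affine change of variables we may assume that $W=|x|^2/2$ and $h=1$. The function $\psi=Pe^{-|x|^2/4}$, normalized in $L^2$, is a combination of Hermite functions of level at most $k$. Hence
$$\int\frac{|\nabla p|^2}p\le4\int|\nabla\psi|^2\le4\Bigl\langle\psi,\Bigl(-\Delta+\frac{|x|^2}4\Bigr)\psi\Bigr\rangle\le2M+4k. \qedhere$$
\end{proof}

Freeze $X_2,\ldots,X_d$, and put $A:=1+\sum_{k\ge2}X_k^2$. Then $W$ is quadratic in $X_1$, and its Hessian in the direction $Z$ lies between $N\Tr Z^2$ and $CN\Tr(ZAZ)$.

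For integers $t\ge0$, let $\Pi_t$ be the spectral projection of $A$ on $[2^t,2^{t+1})$, and let $n_t$ be its rank. Let $\mathcal V_t$ be the space of Hermitian $Z$ such that $\Pi_aZ\Pi_b=0$ unless $\max(a,b)=t$. These spaces form an orthogonal decomposition of $\HH$, with the following properties.
\begin{itemize}
\item[-] The dimension of $\mathcal V_t$ is at most $2Nn_t$.
\item[-] The Hessian of $W$ on $\mathcal V_t$ is at most $CN2^t$.
\item[-] Each $Z\in\mathcal V_t$ has rank at most $2n_t$, so $\Gamma_1\otimes[Z,\cdot\,]$ has rank at most $4nNn_t$. Hence $P$ has degree at most $4n_fnNn_t$ on each translate of $\mathcal V_t$.
\end{itemize}
We apply Lemma \ref{hermite} on the translates of each $\mathcal V_t$, and sum over $t$. This gives
$$\E\bigl[|\nabla_{X_1}\log p|^2\,\big|\,X_2,\ldots,X_d\bigr]\le CN^2\sum_t2^tn_t\le CN^3\tr A .$$
The same bound holds for the other matrices. Together with \eqref{virial}, it proves \eqref{joint} and hence Corollary \ref{YM}. \qed

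\section{Law of the matrices in a quantum state}

In this section we prove Corollary \ref{QM}. We first note that a Yukawa coupling to adjoint fermions satisfies our assumption on $\mathcal Y$. It is a quadratic form in the fermions with one-particle operator $\mathcal D$. Its norm is therefore bounded by a constant times the trace norm of $\mathcal D$, which is at most $CN^2(\sum_k\tr X_k^2)^{1/2}$.

Write the state as a mixture of unit vectors $\psi_a$ with weights $\pi_a$. Its position law has density $p=\sum_a\pi_a|\psi_a|^2$. By the assumptions on $V$ and $\mathcal Y$, the Hamiltonian \eqref{ham} is bounded below, as a quadratic form, by
$$-\frac1{2N}\Delta+\frac c2N^2\sum_k\tr X_k^2-C'N^2 .$$
A state of energy at most $KN^2$ thus satisfies
$$\E\sum_k\tr X_k^2\le C,\qquad\sum_a\pi_a\int|\nabla\psi_a|^2\le CN^3 .$$
By Cauchy--Schwarz, $|\nabla p|^2\le4p\sum_a\pi_a|\nabla\psi_a|^2$, which is the Hoffmann-Ostenhof inequality \cite{HO}. Hence $p\in W^{1,1}$ and \eqref{joint} holds.

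As seen in the proof of Corollary \ref{several}(2), the bound \eqref{joint} alone implies the assumptions of Corollary \ref{several}(1) for the pair $(X_1,X_2)$. If $p$ is rotation invariant, Corollary \ref{several}(2) applies as well. \qed

\section{Appendix: Moment lemma}

Our a priori estimates give only three moments, whereas Theorem \ref{BHthm} requires all of them. They follow from the loop equations themselves, as in \cite{BMP}.

\begin{lem}\label{moments}
Let $G$ be a random particle-generated Nevanlinna function with $\E|G(\ii)|^3<\infty$. Assume that
\begin{equation}\label{compact}
\E\Bigl[\Psi\Bigl(G(u)^2+1+\Bigl(\frac2\beta-1\Bigr)G'(u)\Bigr)+\frac2\beta\sum_a\partial_a\Psi\,Q_G(u_a,u)\Bigr]=0
\end{equation}
whenever $\Psi=\psi(G(u_1),\ldots,G(u_k))$, with $\psi\in C_c^\infty(\C^k)$ and $u_a\in\C_+$, and $u$ is one of the $u_{\pm a}$. Then $G$ satisfies the assumptions of Theorem \ref{BHthm}.
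\end{lem}

\begin{proof}
Fix $u\in\C_+$ and put $Z:=G(u)$. By \eqref{pick}, $\E|Z|^3<\infty$. Let $\chi:\R\to[0,1]$ be smooth, compactly supported, and equal to one near zero. For $q\ge0$ and $t\ge1$, take
$$\Psi=\bar Z^2(1+|Z|^2)^q\,\chi(|Z|^2/t).$$
Its derivatives are at most $C(1+|Z|)^{2q+1}$, uniformly in $t$. By \eqref{compact} and \eqref{pick},
$$\E\bigl[|Z|^4(1+|Z|^2)^q\,\chi(|Z|^2/t)\bigr]\le C\,\E(1+|Z|)^{2q+3}.$$
Letting $t\to\infty$, we see that a finite moment of order $2q+3$ gives a finite moment of order $2q+4$. Taking $q=0,\frac12,1,\ldots$, all moments are finite.

Finally, apply \eqref{compact} to a product of values of $G$ multiplied by $\chi(\sum_{a=1}^k|G(u_a)|^2/t)$, and let $t\to\infty$. Dominated convergence gives the identities required in Theorem \ref{BHthm}.
\end{proof}

\end{document}
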